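\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm,enumitem}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{prp}{Proposition}[section]
\newtheorem{lmm}[prp]{Lemma}
\newtheorem{crl}[prp]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[prp]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[prp]{Remark}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\bP{\mathbb P}
\def\bD{\mathbb D}
\def\cA{\mathcal A}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\d{\textnormal{d}}
\def\dbar{\overline\partial}
\def\one{\mathbf 1}
\def\lra{\longrightarrow}

\title{Closed Curves and Tameness of\\Almost Complex 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that if any two points of a closed almost complex 4-manifold lie on a connected closed pseudoholomorphic curve, then some curve is Poincar\'e dual to a taming symplectic form. This removes the deformation hypotheses from a theorem of Cattalani. If the manifold is merely covered by closed curves, we prove that it is tamed exactly when no curve is null-homologous. We also settle Cattalani's conjecture on homologically positive curves: it holds for irreducible curves and fails for reducible ones.
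\end{abstract}

\tableofcontents

\section{Introduction}\label{intro_sec}

A symplectic form $\omega$ \textit{tames} an almost complex structure $J$ if $\omega(v,Jv)>0$ for all $v\neq0$. Such a form bounds the areas of pseudoholomorphic curves, and Gromov's theory \cite{Gr} uses this bound to produce them. In dimension 4, one may try to go backwards and recover a taming form from a large supply of curves. The obstructions were identified by Sullivan. A \textit{complex cycle} is a closed 2-current which is nonnegative on every \textit{semipositive} form, i.e.\ on every 2-form $\varphi$ with $\varphi(v,Jv)\geq0$ for all $v$.

\begin{prp}[{\cite[Theorems I.7, III.2]{Sullivan}}]\label{Sullivan_prp}
A closed almost complex manifold $(X,J)$ is tamed if and only if no nonzero complex cycle is null-homologous. A class in $H^2(X,\R)$ contains a taming symplectic form if and only if it is positive on every nonzero complex cycle.
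\end{prp}

Throughout, $X$ is connected and $J$ is smooth. A \textit{curve} is a closed pseudoholomorphic curve, which may be singular, reducible, disconnected, or multiply covered. We write $\cH^2$ for the 2-dimensional Hausdorff measure.

Gromov suggested in \cite[Remark 2.4.A$'$]{Gr} that a 4-manifold with enough curves is tamed. His averaging argument applies to smooth families of transverse curves. The closest result to ours is due to Cattalani \cite[Theorem 1]{Cat}. He shows that $J$ is tamed if any two points lie on a connected curve and, in addition, $X$ contains a \textit{free} curve, i.e.\ one whose deformations form a smooth moduli space with submersive evaluation map. His three alternative hypotheses each imply the existence of a free curve. He also observes that sets of dimension less than 2 may be disregarded. We show that no additional hypothesis is needed, and we locate the class of the form.

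\begin{thm}\label{main_thm}
Let $(X,J)$ be a closed almost complex 4-manifold and $Q\subset X$ be a set with $\cH^2(Q)=0$. If any two points of $X-Q$ lie on a common connected curve, then $X$ contains a curve which is Poincar\'e dual to a symplectic form taming $J$.
\end{thm}

This is an almost complex counterpart of the theorem of Chow and Kodaira \cite{CK} that a compact complex surface with two independent meromorphic functions is projective. The set $Q$ cannot be allowed to be a smooth torus; see Example~\ref{torus_eg}.

A single curve through each point does not force tameness, as elliptic Hopf surfaces show. The next theorem says that the evident obstruction is then the only one.

\begin{thm}\label{cover_thm}
Let $(X,J)$ be a closed almost complex 4-manifold in which every point outside a set of $\cH^2$-measure zero lies on a curve. Then $J$ is tamed if and only if no curve in $X$ is null-homologous.
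\end{thm}

The recent preprint \cite[Theorem 1.1]{OAI} proves Donaldson's conjecture that every tamed almost complex structure on a closed 4-manifold is \textit{compatible} with a symplectic form, i.e.\ is tamed by a $J$-invariant one. We use this only to draw the following conclusion.

\begin{crl}\label{AK_crl}
In Theorem~\ref{main_thm}, $J$ is also compatible with some symplectic form. In Theorem~\ref{cover_thm}, $J$ is compatible with some symplectic form if and only if no curve is null-homologous.
\end{crl}

By \cite[Proposition 2.4]{Cat}, $J$ is tamed if there is a closed semipositive form $\varphi$ such that every point lies on a connected curve over which $\varphi$ has positive integral. Conjecture 2.5 of \cite{Cat} asserts that semipositivity is unnecessary. The answer depends on whether the curves may be reducible.

\begin{thm}\label{cnj_thm}
Let $(X,J)$ be a closed almost complex 4-manifold and $\varphi$ be a closed 2-form. Suppose each $x\in X$ lies on a connected curve $C_x$ with $\int_{C_x}\varphi>0$.
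\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item\label{true_it} If $\varphi$ has nonnegative integral over every irreducible component of every $C_x$, in particular if the $C_x$ are irreducible, then $J$ is tamed.
\item\label{false_it} In general, $J$ need not be tamed, even if the $C_x$ have no multiple components. Thus, \cite[Conjecture 2.5]{Cat} is false as stated.
\end{enumerate}
\end{thm}

The positive results all come from a decomposition of complex cycles, in the spirit of Siu's theorem \cite{Siu}. We denote by $T_C$ the current of integration over a curve $C$ and by $T\cdot C$ the intersection number of the homology classes of $T$ and $C$.

\begin{thm}\label{decomp_thm}
Let $T$ be a complex cycle on a closed almost complex 4-manifold and $Y$ be the union of all irreducible curves $C$ with $T\cdot C\leq0$. Then $Y$ is measurable for the mass measure of $T$, and
\begin{equation}\label{decomp_eqn}
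\one_YT=\sum_i a_iT_{C_i}+\sum_k\int_{\cF_k}T_C\,\d\lambda_k(C).
\end{equation}
Both sums are at most countable and converge in mass. Here $a_i>0$, the $C_i$ are distinct irreducible curves, each $\cF_k$ is a compact family of disjoint homologous embedded curves of self-intersection zero, and $\lambda_k$ is a nonzero finite positive measure on $\cF_k$.
\end{thm}

The proof does not deform any curves. We sort them by homology class, and only the classes containing uncountably many curves need attention. The main case is that of positive self-intersection, where the arguments available on a complex surface break down; see Remark~\ref{flat_rmk}. We write each curve as the zero set of a section $s$ of a line bundle with $|\dbar s|\leq K|s|$. The error measured by $K$ can be confined to a thin neighborhood of the curve. For a union of $N$ curves, the error along each of them thus stays bounded on average, while the degree of the bundle grows like $N$. For large $N$, the curvature dominates and forces the mass of $T$ in a ball of radius $r$ centered on these curves to be $O(r^5)$. In dimension 4, this can happen only on a null set. Curves of self-intersection zero instead form laminations, and we show that the restriction of $T$ to each lamination is an integral of its leaves.

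Section~\ref{discussion_sec} contains the examples, including the proof of Theorem~\ref{cnj_thm}\ref{false_it}. Sections~\ref{currents_sec} and~\ref{curves_sec} collect what we need about currents and curves. The construction of the section $s$ is deferred to the appendix. Sections~\ref{positive_sec} and~\ref{zero_sec} treat positive and zero self-intersection, respectively. The main theorems are deduced in Section~\ref{proofs_sec}.

\section{Discussion of results}\label{discussion_sec}

\subsection{Sharpness}

Null-homologous holomorphic tori are used to obstruct tameness in \cite[Proposition 2.2]{Cat}. We show that one can coexist with spheres through all the other points. In particular, the condition $\cH^2(Q)=0$ in Theorem~\ref{main_thm} cannot be relaxed to $\cH^2(Q)<\infty$.

\begin{eg}\label{torus_eg}
There is an almost complex structure $J$ on $X=S^2\times S^2$ with an embedded null-homologous holomorphic torus $S$ such that any two points of $X-S$ are joined by a chain of at most three embedded holomorphic spheres in $X-S$. These spheres lie in the classes $A_1$ and $A_2$ of the two factors.
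\end{eg}

\begin{proof}
Use the coordinates $z_k=e^{x_k+iy_k}$ on $(\C^*)^2\subset X$. The standard structure is given by $I\partial_{x_k}=\partial_{y_k}$. Define a second integrable structure on $(\C^*)^2$ by $I'\partial_{y_1}=\partial_{y_2}$ and $I'\partial_{x_2}=\partial_{x_1}$. It anticommutes with $I$. Choose a smooth function $\phi:\R^2\lra[0,\pi/2]$ which vanishes only at $0$, does so to infinite order, and equals $\pi/2$ outside the unit disk. Then
$$J:=\sin\phi(x_1,x_2)\,I+\cos\phi(x_1,x_2)\,I'$$
is an almost complex structure. It extends to $X$ by $I$. The torus $S:=\{x_1=x_2=0\}$ is $J$-holomorphic and bounds the solid torus $\{|z_1|\leq1,\,|z_2|=1\}$.

Since $J\partial_{y_1}=-\sin\phi\,\partial_{x_1}+\cos\phi\,\partial_{y_2}$, the cylinder
$$x_2=c,\qquad y_2=c'-\int_0^{x_1}\cot\phi(t,c)\,\d t$$
is $J$-holomorphic for all $c\neq0$ and $c'\in\R$. The function $z_2$ is constant on each of its two ends, so its closure is an embedded sphere in the class $A_1$. Along with $S^2\times\{0,\infty\}$, these spheres fill $\{|z_2|\neq1\}$. In the same way, spheres in the class $A_2$ fill $\{|z_1|\neq1\}$. The two sets cover $X-S$, and every sphere of the first kind meets every sphere of the second kind.
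\end{proof}

\begin{proof}[{\bf{\emph{Proof of Theorem~\ref{cnj_thm}\ref{false_it}}}}]
Start with Example~\ref{torus_eg}. Using the complex structure $I'$, blow up a point $p\in S$, and then blow up the point where the proper transform of $S$ meets the exceptional curve. Let $\pi:\widetilde X\lra X$ be the resulting map and $\widetilde I'$ be the lift of $I'$ to a neighborhood of $\pi^{-1}(S)$. Off $\pi^{-1}(p)$, the lift of $J$ to this neighborhood is
$$\widetilde J=\widetilde I'+(\d\pi)^{-1}(J-I')\,\d\pi.$$
The entries of $(\d\pi)^{-1}$ have poles of finite order along $\pi^{-1}(p)$, while $J-I'$ vanishes to infinite order at $p$. Thus, $\widetilde J$ extends smoothly to $\widetilde X$ and equals $\widetilde I'$ along $\pi^{-1}(S)$.

The set $\pi^{-1}(S)$ is therefore a connected $\widetilde J$-curve with three components $\widetilde S,E_1,E_2$. In terms of the exceptional classes $e_1,e_2$,
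$$[\widetilde S]=-e_1-e_2,\qquad [E_1]=e_1-e_2,\qquad [E_2]=e_2.$$
The curve $\widetilde S+E_1+2E_2$ is null-homologous, so $\widetilde J$ is not tamed. Let $\varphi$ be Poincar\'e dual to $A_1+A_2+e_2$. Its integral over the reduced curve $\widetilde S+E_1+E_2$, whose class is $-e_2$, is 1. Every point off this curve lies on a sphere in the class $A_1$ or $A_2$, over which the integral is also 1.
\end{proof}

Theorem~\ref{main_thm} gives a taming form dual to a curve, and Corollary~\ref{AK_crl} gives a compatible form. One cannot ask for both properties at once. (A 4-torus is also used to distinguish taming classes from compatible ones in the revised version of \cite{OAI}.)

\begin{eg}\label{T4_eg}
There is an almost complex structure on $\C^2/\Z[i]^2$ for which any two points lie on a connected curve, but no compatible symplectic form is Poincar\'e dual to a curve.
\end{eg}

\begin{proof}
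Let $(z,w)$ be the coordinates. Choose $\theta$ with $\tan\theta$ irrational and a smooth function $m\geq0$ on $\C/\Z[i]$ with $m(0)=0$ and $m\not\equiv0$. For a tangent vector $v=(a,b)$ at $(z,w)$, set
$$Jv:=\big(ia,\;ib+e^{i\theta}m(w)\overline a\big).$$
The tori $\{z=c\}$ and $\{w=0\}$ are holomorphic, so any two points lie on a connected curve. The form $\Omega:=\d z\wedge\d w$ satisfies $\Omega(v,Jv)=e^{i\theta}m(w)|a|^2$. Its integral over any curve thus lies in $e^{i\theta}\R\cap\Z[i]=\{0\}$. The closed form $\varphi:=\textnormal{Re}(e^{-i\theta}\Omega)$ is semipositive, and is positive on some complex line. Hence, $\int\omega\wedge\varphi>0$ for every compatible $\omega$, whereas $\varphi$ has zero integral over every curve.
\end{proof}

The covering assumption in Theorem~\ref{cover_thm} is needed, since there are Inoue surfaces with $b_2=0$ and no curves \cite{Inoue}. The product of such a surface with $\mathbb{CP}^1$ shows that this theorem does not extend to dimension 6.

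\subsection{Future directions}

We do not know the largest exceptional set that Theorem~\ref{cover_thm} allows. In Example~\ref{torus_eg}, the torus is itself a curve, so this example does not rule out exceptional sets of $\sigma$-finite $\cH^2$-measure. To allow them, one would have to show that a complex cycle concentrated on such a set is a sum of curves. A step in this direction is the result of \cite{OAI} that, under mass and angle bounds, the part of a positive current with positive density is closed.

Homological positivity of the kind in Theorem~\ref{cnj_thm} also appears in the work of Edwards, Millett, and Sullivan \cite{EMS}, where it bounds the volumes of the leaves of a compact foliation. A taming form gives such a bound too, but the curves in Theorem~\ref{cnj_thm} need not form a foliation. It would be interesting to find a common generalization in higher dimensions.

\section{Preliminaries: currents}\label{currents_sec}

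From now on, $(X,J)$ is a closed almost complex 4-manifold with a Hermitian metric, whose fundamental form is $\omega_0$. The letter $K$ denotes constants which may change from line to line. Let $\bP\lra X$ be the bundle of complex tangent lines. For $\ell\in\bP$, a unit vector $v\in\ell$, a 2-form $\varphi$, and a real or complex 1-form $\eta$, set
$$\varphi(\ell):=\varphi(v,Jv),\qquad |\eta|_\ell^2:=|\eta(v)|^2+|\eta(Jv)|^2.$$
For a real function $u$, let $\d^cu:=-\d u\circ J$. Then
\begin{equation}\label{linear_eqn}
(\d u\wedge\d^cu)(\ell)=|\d u|_\ell^2,\qquad |(\eta\wedge\eta')(\ell)|\leq|\eta|_\ell|\eta'|_\ell .
\end{equation}
At a critical point of $u$, the number $(\d\d^cu)(\ell)$ is the trace of the Hessian of $u$ on $\ell$.

Let $T$ be a complex cycle. By the Hahn--Banach and Riesz theorems, there is a finite positive measure $\widehat\mu$ on $\bP$ with
$$T(\varphi)=\int_\bP\varphi(\ell)\,\d\widehat\mu(\ell)$$
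for all 2-forms $\varphi$. This formula extends $T$ to continuous forms. The pushforward $\mu=\mu_T$ of $\widehat\mu$ to $X$ is the \textit{mass measure} of $T$. It is determined by $\int f\,\d\mu=T(f\omega_0)$. For a measurable set $B\subset X$, the current $\one_BT$ is obtained by integrating only over the lines based in $B$. It need not be closed.

We use two standard facts about normal currents \cite[4.1.21, 4.1.31]{Federer}. First, $\mu(Q)=0$ whenever $\cH^2(Q)=0$. Second, a complex cycle supported on an irreducible curve $C$ equals $aT_C$ for some $a\geq0$. The latter is the constancy theorem on the connected smooth part of $C$, combined with the former at the singular points.

We call a point $x\in X$ \textit{thin} for $T$ if $\mu(B_r(x))=O(r^5)$ as $r\to0$.

\begin{lmm}\label{thin_lmm}
The set of thin points has $\mu$-measure zero.
\end{lmm}

\begin{proof}
It is the union of the closed sets $X_n:=\{x:\mu(B_r(x))\leq nr^5~\forall r>0\}$. Each $X_n$ is covered by $O(r^{-4})$ balls of radius $r$ centered on it, so $\mu(X_n)=O(r)$ as $r\to0$.
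\end{proof}

\section{Preliminaries: curves}\label{curves_sec}

An \textit{irreducible curve} is the image of a nonconstant pseudoholomorphic map from a closed connected Riemann surface, taken with multiplicity one. It is parameterized by its normalization and is an embedded surface outside a finite set of singular points. A general curve is a nonempty finite sum of irreducible curves with positive integer multiplicities. Two distinct irreducible curves meet in finitely many points, each of which contributes positively to their intersection number. By the theorem of Micallef and White, near any of its points, a curve is carried by a $C^1$ chart to a complex curve in $\C^2$, with singular points going to singular points. For these facts, see \cite{MW} and \cite[Chapter 2, Appendix E]{MS}.

\begin{lmm}\label{embedded_lmm}
In a set of pairwise disjoint irreducible curves, all but countably many are embedded.
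\end{lmm}

\begin{proof}
Otherwise, uncountably many singular ones are parameterized by the same surface $\Sigma$. As $C^0(\Sigma,X)$ is separable, one of these parameterizations, $\iota$, is a uniform limit of others, $\iota_n$, whose images miss $C:=\iota(\Sigma)$. A singular point of $C$ has a neighborhood $B$ such that $(B,B\cap C)$ is homeomorphic to the cone over $(S^3,\cK)$, where $\cK$ is the link of a plane curve singularity.

Let $\cK_1$ be a component of $\cK$ and $\Delta\subset\Sigma$ be a disk parameterizing the inner half of the cone over $\cK_1$. For large $n$, $\iota_n(\Delta)\subset B-C$. The radial projection of $\iota_n|_{\partial\Delta}$ is then a loop $\gamma$ which is null-homotopic in $S^3-\cK$. It lies in a tubular neighborhood $V$ of $\cK_1$ and is homotopic to $\cK_1$ within $V$. If $\cK$ has another component, this contradicts the positivity of its linking number with $\cK_1$. If not, $\cK$ is a nontrivial knot \cite[Corollary 7.3]{Milnor}. By the loop theorem, $\pi_1(V-\cK)$ then injects into $\pi_1(S^3-\cK)$, which is again a contradiction.
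\end{proof}

A curve is generally not the zero set of a holomorphic function, even locally. The following substitute is proved in the appendix.

\begin{prp}\label{section_prp}
For every irreducible curve $C$, there are a smooth Hermitian line bundle $L\lra X$ with $c_1(L)$ Poincar\'e dual to $C$, a smooth unitary connection $\nabla$ on $L$, and a $C^1$ section $s$ of $L$ such that
$$s^{-1}(0)=C\qquad\textnormal{and}\qquad|\nabla^{0,1}s|\leq K|s|.$$
\end{prp}

Taking tensor products gives such data for any finite union $D$ of distinct irreducible curves. On $X-D$, define a function $u$ and real 1-forms $\alpha$ and $\beta$ by
\begin{equation}\label{data_eqn}
u:=\log|s|,\qquad\nabla s=(\d u+i\alpha)s,\qquad\beta:=\alpha-\d^cu.
\end{equation}
We set $u=-\infty$ on $D$. The bound on $\nabla^{0,1}s$ says precisely that the continuous form $\beta$ is bounded. Let $\Theta$ be $i$ times the curvature of $\nabla$. This is a smooth closed real 2-form on $X$, Poincar\'e dual to $2\pi[D]$, and $\d\alpha=-\Theta$ on $X-D$. All of $u,\alpha,\beta,\Theta$ are additive under tensor products.

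\section{Curves of positive self-intersection}\label{positive_sec}

In this section, $T$ is a complex cycle with the measures $\widehat\mu$ and $\mu$ of Section~\ref{currents_sec}. Our aim is Proposition~\ref{positive_prp}. We begin with an integration by parts.

\begin{lmm}\label{parts_lmm}
Let $D$, $u$, $\beta$, and $\Theta$ be as in (\ref{data_eqn}). If $F:\R\lra\R$ is smooth, nonincreasing, and equal to a constant $c$ near $-\infty$, then
\begin{equation}\label{parts_eqn}
\int_\bP\Big(F(u)\,\Theta(\ell)+\tfrac12|F'(u)|\big(|\d u|_\ell^2-|\beta|^2\big)\Big)\d\widehat\mu\;\leq\;2\pi c\;T\cdot D.
\end{equation}
Near $D$, the integrand is understood to be $c\,\Theta(\ell)$.
\end{lmm}

\begin{proof}
The form $\tau:=F(u)\Theta-F'(u)\,\d u\wedge\alpha$ is continuous on $X$. If $s$ is smooth, then
$$\tau=c\,\Theta-\d\big((F(u)-c)\alpha\big),$$
so $T(\tau)=2\pi c\,T\cdot D$. This identity does not depend on the zero set of $s$, and $\tau$ converges uniformly when $s$ is approximated in $C^1$. It therefore holds for our $s$. By (\ref{linear_eqn}),
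$$(\d u\wedge\alpha)(\ell)\geq|\d u|_\ell^2-|\d u|_\ell|\beta|\geq\tfrac12\big(|\d u|_\ell^2-|\beta|^2\big),$$
which gives (\ref{parts_eqn}).
\end{proof}

The first claim of the next lemma is due to Elkhadhra \cite[Lemma 1, Theorem 2]{Elk}. The second is a variant of the positivity of intersections in \cite[Theorem 2]{Cat}. Both follow quickly from (\ref{parts_eqn}).

\begin{lmm}\label{atom_lmm}
If $C$ is an irreducible curve, then $\one_CT=aT_C$ for some $a\geq0$. If $\mu(C)=0$, then $T\cdot C\geq0$.
\end{lmm}

\begin{proof}
Fix a smooth nonincreasing $F_0$ equal to 1 on $(-\infty,0]$ and to 0 on $[1,\infty)$. Applying (\ref{parts_eqn}) to $D=C$ and $F_t:=F_0(\cdot-t)$ gives
$$\tfrac12\int|F_t'(u)|\,|\d u|_\ell^2\,\d\widehat\mu\leq2\pi\,T\cdot C+K\mu(u\leq t+1).$$
Letting $t\to-\infty$ proves the second claim. In any case, the left side is bounded independently of $t$. For a smooth 1-form $\gamma$, the Cauchy--Schwarz inequality now gives
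$$|T(F_t(u)\,\d\gamma)|=|T(F_t'(u)\,\d u\wedge\gamma)|\leq K\|\gamma\|_\infty\,\mu(t\leq u\leq t+1)^{1/2}.$$
As $t\to-\infty$, the right side tends to 0 and $F_t(u)$ tends to $\one_C$. Thus, $\one_CT$ is a complex cycle supported on $C$.
\end{proof}

The next lemma spreads out curvature along a singular curve. It adapts a familiar gluing argument from K\"ahler geometry; compare \cite[Section 3]{DP}.

\begin{lmm}\label{curvature_lmm}
Let $D$ be the union of distinct irreducible curves $C_1,\dots,C_N$ and $\Phi$ be a smooth 2-form with $\int_{C_j}\Phi>0$ for every $j$. There is $\psi\in C^\infty(X)$ such that $(\Phi+\d\d^c\psi)(\ell)>0$ for every line $\ell\in\bP$ based at a point of $D$.
\end{lmm}

\begin{proof}
Let $P\subset D$ be a finite set which contains the singular points of $D$ and meets every $C_j$. Choose disjoint small closed balls $B_p$ around the points $p\in P$. A large multiple $\psi_p$ of the squared distance to $p$ makes $\Phi+\d\d^c\psi_p$ positive on all lines over $B_p$.

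On the normalization of $C_j$, choose a positive area form $\sigma_j$ with integral less than $\int_{C_j}\Phi$. For a suitable $\varepsilon_j>0$, we can solve
$$\Phi+\d\d^c\phi=\sigma_j+\varepsilon_j\sum_q\delta_q,$$
where $q$ runs over the preimages of $P$. This yields a smooth function $\phi$ on $D-P$ which tends to $-\infty$ at $P$ and satisfies $\Phi+\d\d^c\phi>0$ on the Riemann surface $D-P$.

Take $M$ so large that $\phi>\psi_p-M+1$ near $D\cap\partial B_p$ for every $p$. On $D\cap B_p$, replace $\phi$ by a regularized maximum of $\phi$ and $\psi_p-M$ \cite[Lemma I.5.18]{Dem}. The new function satisfies the same inequality on $D-P$ and equals $\psi_p-M$ near $p$. Extend it to $\psi_0\in C^\infty(X)$, equal to $\psi_p-M$ on a neighborhood of each $p$ in $X$. Then $\Phi+\d\d^c\psi_0$ is positive on the tangent lines of $D-P$ and on all lines over an open neighborhood $V$ of $P$.

Let $\rho\geq0$ be a smooth function which vanishes on $D$ and equals the squared distance to $D$ near the compact set $D-V$. On $\bP|_D$, the function $(\d\d^c\rho)(\ell)$ is nonnegative. It is positive on the lines over $D-V$ which are not tangent to $D$. Thus, $(\Phi+\d\d^c\psi_0)(\ell)>0$ wherever $(\d\d^c\rho)(\ell)=0$. As $\bP|_D$ is compact, $\psi:=\psi_0+t\rho$ works for large $t$.
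\end{proof}

For each irreducible curve $C$, fix once and for all data as in Proposition~\ref{section_prp}. Let $K_C$ be the supremum of the corresponding $|\beta|$ and set
$$\kappa(C):=(1+K_C)^2\,\textnormal{area}(C).$$
We need nothing about this number except that it is finite.

\begin{prp}\label{decay_prp}
Let $C_1,\dots,C_N$ be distinct irreducible curves and $D$ be their sum. If $T\cdot D\leq0$ and $D\cdot C_j>\kappa(C_j)$ for every $j$, then every point of $D$ is thin for $T$.
\end{prp}

\begin{proof}
Let $\nabla_j$ and $\beta_j$ belong to the data fixed for $C_j$. Choose smooth functions $\chi_j:X\lra[0,1]$ equal to 1 near $C_j$, and set
$$b:=1+\sum_jK_{C_j}\chi_j.$$
The sets $C_i\cap C_j$ with $i\neq j$ are finite. By dominated convergence, $\int_{C_j}b^2\omega_0$ tends to $\kappa(C_j)$ as the support of each $\chi_i$ shrinks to $C_i$. We may thus fix the $\chi_i$ so that
\begin{equation}\label{degree_eqn}
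\int_{C_j}b^2\omega_0<D\cdot C_j\qquad\forall j.
\end{equation}
The form $(1-\chi_j)\beta_j$ is continuous on $X$. Approximate it to within $1/N$ by a smooth real 1-form $\gamma_j$, and replace $\nabla_j$ by $\nabla_j-i\gamma_j$. This replaces $\beta_j$ by $\beta_j-\gamma_j$, whose norm is at most $K_{C_j}\chi_j+1/N$. The tensor product of the modified data is a set of data for $D$ with $|\beta|\leq b$.

Since $\int_{C_j}\Theta=2\pi D\cdot C_j$ and $2\pi>\frac52$, (\ref{degree_eqn}) allows us to apply Lemma~\ref{curvature_lmm} to $\Phi=\Theta-\frac52b^2\omega_0$. With the resulting $\psi$, multiply the norm on $L$ by $e^{-\psi}$ and replace $\nabla$ by $\nabla-\d\psi-i\,\d^c\psi$. The new connection is unitary for the new norm. This change leaves $\beta$ as it was and adds $\d\d^c\psi$ to $\Theta$. We may therefore assume that
\begin{equation}\label{gain_eqn}
\Theta(\ell)-\tfrac52b^2\geq\varepsilon
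\end{equation}
for some $\varepsilon>0$ and all lines $\ell$ over a neighborhood $V$ of $D$.

For $M>0$, choose a smooth function $\eta_M:\R\lra\R$ which is constant near $-\infty$ and satisfies $0\leq\eta_M'\leq1$ and $\eta_M(t)=t$ for $t\geq-M$. The function $F_M:=e^{-5\eta_M}$ is nonincreasing, $|F_M'|\leq5F_M$, and $F_M(t)\leq e^{-5t}$. By (\ref{parts_eqn}) and $T\cdot D\leq0$,
$$\int_\bP F_M(u)\big(\Theta(\ell)-\tfrac52b^2\big)\,\d\widehat\mu\leq0.$$
Outside $V$, the function $u$ is bounded, so the integrand is bounded independently of $M$. Along with (\ref{gain_eqn}), this gives
$$\int_VF_M(u)\,\d\mu\leq K,$$
with $K$ independent of $M$. If $x\in D$ and $r$ is small, then $B_r(x)\subset V$ and $|s|\leq K'r$ on $B_r(x)$, because $s$ is $C^1$. For large $M$, it follows that $F_M(u)\geq(K'r)^{-5}$ on this ball. Hence, $\mu(B_r(x))\leq K(K'r)^5$.
\end{proof}

\begin{prp}\label{positive_prp}
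Let $A\in H_2(X,\Z)$ satisfy $A\cdot A>0$ and $T\cdot A\leq0$. All but countably many irreducible curves in the class $A$ consist of points that are thin for $T$.
\end{prp}

\begin{proof}
Suppose uncountably many of them contain a point which is not thin. For some integer $N$, infinitely many of these satisfy $\kappa(C)<N$. Choose $N$ of them, $C_1,\dots,C_N$, and let $D$ be their sum. Then $T\cdot D\leq0$ and $D\cdot C_j=N\,A\cdot A>\kappa(C_j)$. This contradicts Proposition~\ref{decay_prp}.
\end{proof}

\begin{rmk}\label{flat_rmk}
If $J$ is integrable, one can take $\beta=0$, and a single curve of positive self-intersection suffices for the argument. In general, no local argument near one curve can work. Over a Riemann surface of genus $g\geq2$, there is a flat $\textnormal{SL}_2(\R)$-bundle of rank 2 with Euler number $g-1$ \cite{MilnorFlat}. Give its total space an almost complex structure for which the fibers and the horizontal leaves are holomorphic. The parallel area form of the fibers defines a nowhere vanishing exact semipositive form on the total space. Viewed as a current, it has no thin points and has intersection number 0 with the zero section, whose self-intersection is positive.
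\end{rmk}

\section{Curves of self-intersection zero}\label{zero_sec}

Let $C_0$ be an embedded irreducible curve with $C_0\cdot C_0=0$. Identify a closed tubular neighborhood of it with $C_0\times\bD$, compatibly with the orientations, where $\bD\subset\C$ is the closed unit disk. We write its points as $(z,w)$. For a small $\varepsilon>0$, let $\cF$ be the $C^3$-closure of the set of smooth functions $f:C_0\lra\C$ with $\|f\|_{C^4}<\varepsilon$ whose graph $C_f$ is a curve. We call $\cF$ a \textit{parallel family}. It is compact by the Arzel\`a--Ascoli theorem. By elliptic regularity, $C_f$ is a smooth embedded curve for every $f\in\cF$. These curves are homologous to $C_0$ and thus pairwise disjoint. For $\cG\subset\cF$, let $Z_\cG$ be the union of the $C_f$ with $f\in\cG$.

\begin{lmm}\label{Harnack_lmm}
There are a constant $K$ and smooth functions $s_f:C_0\times\bD\lra\C$, for $f\in\cF$, such that
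\begin{equation}\label{sf_eqn}
K^{-1}|w-f(z)|\leq|s_f(z,w)|\leq K|w-f(z)|,\qquad|\dbar s_f|\leq K|s_f|.
\end{equation}
Furthermore,
\begin{equation}\label{Harnack_eqn}
\max|f-g|\leq K\min|f-g|\qquad\forall f,g\in\cF.
\end{equation}
\end{lmm}

\begin{proof}
The form $\d w-\d f$ identifies the normal space of $C_f$ at $(z,f(z))$ with $\C$. It carries $J$ to a complex structure $j_f(z)$ on the real vector space $\C$. Let $M_f(z)$ be the real-linear automorphism of $\C$ which fixes $1$ and sends $j_f(z)1$ to $i$. Set
$$s_f(z,w):=M_f(z)\big(w-f(z)\big).$$
The map $M_f(z)$ is a smooth function of the 1-jet of $f$ at $z$. Hence, $M_f^{\pm1}$ and $s_f$ are bounded in $C^2$, uniformly in $f$. By construction, $\dbar s_f=0$ along $C_f$. This gives (\ref{sf_eqn}).

If $f\neq g$, the restriction $h$ of $s_g$ to $C_f$ has no zeros. Let $v:=\log|h|$. By (\ref{sf_eqn}), the closed form $\d\arg h$ equals $\d^cv+\beta$ with $|\beta|\leq K$. Thus,
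$$\d(\d^cv+\beta)=0.$$
Transported to $C_0$, this is an equation in divergence form whose ellipticity constants and data are bounded independently of $f$ and $g$. Multiplying by $v$ and integrating bounds $\|\d v\|_{L^2}$. The Poincar\'e inequality and the local boundedness estimate \cite[Theorem 8.17]{GT} then bound the oscillation of $v$. Since $|h|$ is comparable to $|f-g|$, (\ref{Harnack_eqn}) follows.
\end{proof}

We now show that the restriction of a complex cycle to $Z_\cF$ comes from a transverse measure, as for Sullivan's foliation cycles \cite{Sullivan}. The cutoff argument below is of Skoda--El Mir type. An angular estimate is combined with the Cauchy--Schwarz inequality in a similar way in the density splitting theorem of \cite{OAI}.

\begin{prp}\label{zero_prp}
Let $\cF$ be a parallel family around $C_0$ and $T$ be a complex cycle with $T\cdot C_0\leq0$. There is a finite positive measure $\lambda$ on $\cF$ such that
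$$\one_{Z_\cF}T=\int_\cF T_{C_f}\,\d\lambda(f).$$
\end{prp}

\begin{proof}
Let $\rho\geq0$ be a smooth function on $\C$ with integral 1 which is positive on $\{|\zeta|\leq2\}$ and supported in $\{|\zeta|<3\}$. Let $\sigma$ be the standard area form of $\C$. For $r$ below a bound independent of $f$, the closed form $r^{-2}\rho(s_f/r)\,s_f^*\sigma$ is supported in the interior of $C_0\times\bD$ and is Poincar\'e dual to $C_f$. Hence, $T$ is nonpositive on it. For a unit vector $v\in\ell$,
$$(s_f^*\sigma)(\ell)=\tfrac12|\d s_f|_\ell^2-2|\dbar s_f(v)|^2\geq\tfrac12|\d s_f|_\ell^2-K|s_f|^2.$$
It follows that
\begin{equation}\label{energy_eqn}
r^{-2}\int_{\{|s_f|\leq2r\}}|\d s_f|_\ell^2\,\d\widehat\mu\leq K\mu\big(|s_f|<3r\big),
\end{equation}
with $K$ independent of $f$ and $r$.

We next show that $\one_{Z_\cG}T$ is closed for every compact $\cG\subset\cF$. Fix $z_0\in C_0$. For a small $\delta>0$, choose a maximal collection $f_1,\dots,f_n\in\cG$ whose values at $z_0$ are at least $\delta$ apart, and write $s_i:=s_{f_i}$. By (\ref{sf_eqn}) and (\ref{Harnack_eqn}), the sets $\{|s_i|\leq r\}$ cover $Z_\cG$ if $r$ is a sufficiently large fixed multiple of $\delta$. By (\ref{Harnack_eqn}), the values $f_i(z)$ are at least $\delta/K$ apart for every $z$. Counting points in a disk of radius comparable to $\delta$, we see that the number of sets $\{|s_i|<3r\}$ containing any one point is bounded independently of $\delta$.

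Let $\chi:\C\lra[0,1]$ be smooth, equal to 1 on $\bD$, and supported in $\{|\zeta|<2\}$. Define
$$\chi_\delta:=1-\prod_{i=1}^n\big(1-\chi(s_i/r)\big).$$
This function equals 1 on $Z_\cG$, so its differential vanishes there. It is supported in the $K\delta$-neighborhood $W_\delta$ of $Z_\cG$. By (\ref{energy_eqn}) and the bounded overlap,
$$\int_\bP|\d\chi_\delta|_\ell^2\,\d\widehat\mu\leq K\sum_i\mu\big(|s_i|<3r\big)\leq K\mu(X).$$
For every smooth 1-form $\gamma$, we thus have
$$|T(\chi_\delta\,\d\gamma)|=|T(\d\chi_\delta\wedge\gamma)|\leq K\|\gamma\|_\infty\,\mu(W_\delta-Z_\cG)^{1/2}.$$
As $Z_\cG$ is compact, the right side tends to 0 with $\delta$, and $\chi_\delta$ tends to $\one_{Z_\cG}$ pointwise. Hence, $\one_{Z_\cG}T$ is closed.

The map $Z_\cF\lra\cF$ sending $C_f$ to $f$ is continuous. Disintegrating $\widehat\mu$ along it gives
$$\one_{Z_\cF}T=\int_\cF T_f\,\d\nu(f),$$
where $\nu$ is a finite measure and $T_f$ is given by a probability measure on $\bP|_{C_f}$. For each $\gamma$, the function $f\mapsto T_f(\d\gamma)$ has zero integral over every compact subset of $\cF$, so it vanishes almost everywhere. Letting $\gamma$ run over a countable $C^1$-dense set, we conclude that almost every $T_f$ is a complex cycle supported on $C_f$. Thus, $T_f=T_{C_f}/\textnormal{area}(C_f)$ for almost every $f$.
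\end{proof}

\section{Proofs of the main theorems}\label{proofs_sec}

We first prove Theorem~\ref{decomp_thm}. Theorems~\ref{main_thm} and~\ref{cover_thm} follow from it by convexity arguments, and Theorem~\ref{cover_thm} implies Theorem~\ref{cnj_thm}\ref{true_it}. We will repeatedly use that the class of an irreducible curve of self-intersection zero pairs nonnegatively with every irreducible curve.

\begin{proof}[{\bf{\emph{Proof of Theorem~\ref{decomp_thm}}}}]
Distinct irreducible curves meet in $\mu_T$-null sets, so only countably many irreducible curves $C_i$ have positive $\mu_T$-measure. By Lemma~\ref{atom_lmm},
$$T=\sum_ia_iT_{C_i}+R,$$
where $a_i>0$, the sum converges in mass, and $R$ is a complex cycle which gives no mass to any curve. By the same lemma, $R\cdot C\geq0$ for every curve $C$. If $C$ is an irreducible curve other than the $C_i$, every term on the right side of $T\cdot C=\sum a_i\,C_i\cdot C+R\cdot C$ is nonnegative. For such a curve,
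\begin{equation}\label{disjoint_eqn}
T\cdot C\leq0\quad\Longrightarrow\quad R\cdot C=0\quad\textnormal{and}\quad C\cap C_i=\emptyset~~\forall i.
\end{equation}
Consequently, either $C_i\subset Y$, or $T\cdot C_i>0$ and $C_i\cap Y$ is countable. Thus, $\one_YT_{C_i}$ is either $T_{C_i}$ or $0$. It remains to show that $Y$ is $\mu_R$-measurable and that $\one_YR$ has the form of the second sum in (\ref{decomp_eqn}).

Let $\cA\subset H_2(X,\Z)$ be the countable set of classes $A$ which satisfy $T\cdot A\leq0$ and contain uncountably many irreducible curves. The remaining classes contribute only countably many curves to $Y$, and so a $\mu_R$-null set. If $A\in\cA$, then $A\cdot A\geq0$ by the positivity of intersections and $R\cdot A=0$ by (\ref{disjoint_eqn}). If $A\cdot A>0$, the union of the irreducible curves in the class $A$ is $\mu_R$-null by Proposition~\ref{positive_prp} and Lemma~\ref{thin_lmm}, applied to $R$.

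Suppose $A\in\cA$ and $A\cdot A=0$. The irreducible curves in this class are pairwise disjoint. By Lemma~\ref{embedded_lmm}, all but countably many are embedded. A parallel family around an embedded one contains all curves $C^\infty$-close to it. The space of smooth maps from a given closed surface to $X$ is second countable, so countably many parallel families contain all the embedded curves in the class $A$.

Enumerate the families obtained from all such classes as $\cF_1,\cF_2,\dots$. Let $A_k$ be the class of the curves in $\cF_k$ and $Z_k:=Z_{\cF_k}$. We have shown that $Y$ is the union of the compact sets $Z_k$ and a $\mu_R$-null set. Set $R_0:=R$ and $R_k:=\one_{X-Z_k}R_{k-1}$. Suppose inductively that $R_{k-1}$ is a complex cycle with $R_{k-1}\cdot A_j\leq0$ for all $j$. By Proposition~\ref{zero_prp},
$$R_{k-1}-R_k=\int_{\cF_k}T_C\,\d\lambda_k(C)$$
for some finite positive measure $\lambda_k$. Hence, $R_k$ is a complex cycle, and $R_k\cdot A_j\leq0$ because $A_k\cdot A_j\geq0$. Summing over $k$ and discarding the zero terms gives (\ref{decomp_eqn}). The sum converges in mass because its terms are restrictions of $R$ to disjoint sets.
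\end{proof}

\begin{proof}[{\bf{\emph{Proof of Theorem~\ref{main_thm}}}}]
We claim that every nonzero complex cycle $T$ has positive intersection number with some curve. If not, the set $Y$ in Theorem~\ref{decomp_thm} contains $X-Q$. Since $\mu_T(Q)=0$, $T$ itself is then given by (\ref{decomp_eqn}). Let $\mathcal W$ be the collection of the curves $C_i$ in this formula. If there are none, let $\mathcal W$ consist of one curve from one of the families $\cF_k$.

Choose a point of $X-Q$ lying on a member of $\mathcal W$ and a point of $X-Q$ lying on no member. A connected curve through both has an irreducible component $C\notin\mathcal W$ which meets a member of $\mathcal W$. With $A_k$ denoting the class of the curves in $\cF_k$,
$$T\cdot C=\sum_ia_i\,C_i\cdot C+\sum_k\lambda_k(\cF_k)\,A_k\cdot C.$$
All the terms are nonnegative and at least one is positive. This contradiction proves the claim.

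The classes of the complex cycles of mass 1 form a nonempty compact convex set $\mathcal B\subset H_2(X,\R)$. By the claim, it is disjoint from the closed convex cone
$$\mathcal N:=\{B\in H_2(X,\R):B\cdot C\leq0\textnormal{ for every curve }C\}.$$
As the intersection form is nondegenerate, some class $A$ pairs positively with all of $\mathcal B$ and nonpositively with all of $\mathcal N$. By the bipolar theorem, $A$ lies in the closure of the convex cone generated by the classes of curves. Positivity on $\mathcal B$ is an open condition, so we may replace $A$ by a positive rational combination of curves. After clearing denominators, $A$ is the class of a curve. By Proposition~\ref{Sullivan_prp}, its Poincar\'e dual contains a taming symplectic form.
\end{proof}

\begin{proof}[{\bf{\emph{Proof of Theorem~\ref{cover_thm}}}}]
A taming symplectic form has positive integral over every curve, so it excludes null-homologous curves. Conversely, suppose $J$ is not tamed. By Proposition~\ref{Sullivan_prp}, there is a nonzero null-homologous complex cycle $T$. The set $Y$ in Theorem~\ref{decomp_thm} then contains every curve and so has full $\mu_T$-measure. Passing to homology in (\ref{decomp_eqn}) gives a nonempty, absolutely convergent sum
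$$\sum_nt_nB_n=0\in H_2(X,\R),$$
where $t_n>0$ and each $B_n$ is the class of an irreducible curve.

A linear functional which is nonnegative on all the $B_n$ must vanish on all of them. The convex cone that they generate therefore lies in no closed half-space of their span, and so is the whole span. In particular, $-B_1$ is a finite nonnegative combination of the $B_n$. These classes are rational, so the coefficients can be taken to be rational. Clearing denominators and multiplying by the order of the torsion subgroup gives a curve whose class in $H_2(X,\Z)$ is zero.
\end{proof}

\begin{proof}[{\bf{\emph{Proof of Theorem~\ref{cnj_thm}\ref{true_it}}}}]
Suppose $J$ is not tamed. By Theorem~\ref{cover_thm}, there is a null-homologous curve $D=\sum m_iD_i$, with the $D_i$ irreducible and distinct. By the positivity of intersections, every other irreducible curve is disjoint from $D$. For $x\in D$, the components of the connected curve $C_x$ are thus among the $D_i$. If $x$ lies on $D_i$ and on no other $D_j$, then $D_i$ is one of them. Hence, $\int_{D_i}\varphi\geq0$ for every $i$, with strict inequality for some $i$. This contradicts $\int_D\varphi=0$.
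\end{proof}

\appendix

\section{Proof of Proposition~\ref{section_prp}}

We first treat a singular point $p\in C$, using a Weierstrass polynomial. By the local description in Section~\ref{curves_sec}, $C$ has finitely many branches at $p$. The tangent planes of each branch converge at $p$ to a complex line, which is its tangent cone. Choose a complex line in $T_pX$ different from all of these.

There is a smooth chart $(z,w)\in\C^2$ centered at $p$ in which the disks $\{z=c\}$ are $J$-holomorphic, $w$ is a holomorphic coordinate on each of them, and $\{z=0\}$ is tangent to the chosen line. This is the Nijenhuis--Woolf theorem with parameters: after a rescaling which makes $J$ close to a constant structure, the implicit function theorem perturbs a family of parallel affine disks to a smooth family of $J$-holomorphic ones. See \cite[Lemma 5.4]{Taubes}.

For a suitable small bidisk $U_p=\Delta\times\Delta'$, the projection $C\cap U_p\lra\Delta$ is proper, has only $p$ over $0$, and is a smooth covering of some degree $m$ over $\Delta-0$. Its sheets are locally the graphs of functions $f_1,\dots,f_m$. As $z\to0$, $f_i(z)$ tends to 0, and $\d f_i$ approaches the linear map whose graph is the tangent line of the branch containing that sheet. In particular, the $\d f_i$ are bounded. Define
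$$s_p(z,w):=\prod_{i=1}^m\big(w-f_i(z)\big)\quad\textnormal{for }z\neq0,\qquad s_p(0,w):=w^m.$$
This function is continuous, is smooth off $\{z=0\}$, and has zero set $C\cap U_p$. It is a submersion along $C\cap U_p-p$. Each branch contributes a fixed number of sheets, so
$$\d s_p=\sum_i(\d w-\d f_i)\prod_{j\neq i}(w-f_j)$$
extends continuously over $\{z=0\}$. Thus, $s_p$ is $C^1$.

At the point $(z,f_i(z))$, the form $\d w-\d f_i$ vanishes on the tangent line of $C$ and is complex linear on the complementary vertical line. It is therefore complex linear there. At $(z,w)$, this form has the same bounded coefficients, while $J$ has changed by at most $K|w-f_i(z)|$. Hence,
$$\big|\dbar(w-f_i)\big|\leq K|w-f_i|.$$
By the Leibniz rule and continuity, $|\dbar s_p|\leq K|s_p|$ on $U_p$. We take the sets $U_p$ for the different singular points to be disjoint.

Let $C^*$ be the smooth part of $C$ and $\mathcal V:=TX|_{C^*}/TC^*$ be its normal bundle, a complex line bundle. Choose a tubular neighborhood of $C^*$, with projection $\pi$. The tautological section $s_0$ of $\pi^*\mathcal V$ vanishes exactly on $C^*$, and its derivative there is the complex-linear projection $TX\lra\mathcal V$. Over $C^*\cap U_p$, the form $\d s_p$ is a complex-linear trivialization of $\mathcal V$. We use it to glue $\pi^*\mathcal V$ to the trivial bundle near $p$. Under this identification, $s_0$ and $s_p$ have the same 1-jet along $C^*\cap U_p$. Interpolate between them with a cutoff function which equals 1 near $p$ and is supported in $U_p$.

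After shrinking, we obtain a line bundle on a neighborhood $U$ of $C$ and a $C^1$ section $s$ with zero set $C$, which equals $s_p$ near each singular point $p$. Near every point of $C^*$, the section $s$ is smooth and transverse to zero, and its derivative along $C^*$ is complex linear. Thus, $|\nabla^{0,1}s|\leq K|s|$ holds near every point of $C$, for any connection $\nabla$.

Finally, extend the bundle to $X$ by gluing it to the trivial bundle on $X-C$, identifying $s$ with the constant section 1 over $U-C$. The result is a $C^1$ complex line bundle, and so is $C^1$-isomorphic to a smooth one, $L$. Give $L$ a smooth Hermitian metric and a smooth unitary connection. A $C^1$ change of trivialization or a change of connection alters $\nabla s$ by a continuous 1-form times $s$. The bound $|\nabla^{0,1}s|\leq K|s|$ therefore holds near every point of $X$, and globally by compactness. The section $s$ lifts $c_1(L)$ to a class in $H^2(X,X-C;\Z)\cong H_2(C,\Z)\cong\Z$. This class is the positive generator, because $s$ vanishes transversely and positively along $C^*$. Thus, $c_1(L)$ is Poincar\'e dual to $C$. \qed

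\end{document}
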